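\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{observation}[lemma]{Observation}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\title{On Colorings of Squares of Line Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Erd\H{o}s and Ne\v{s}et\v{r}il conjectured that the square of the line graph
of a graph of maximum degree $\Delta$ can be colored with $\frac54\Delta^2$
colors. We prove that $(\frac43+o(1))\Delta^2$ colors suffice. Earlier bounds
had leading coefficient above $1.7$. For bipartite graphs whose two sides have
maximum degrees $\Delta_A$ and $\Delta_B$ we prove the bound
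$(1+o(1))\Delta_A\Delta_B$, which is asymptotically optimal. For the fractional
chromatic number, both bounds hold for all degrees with no error term.
The colorings are obtained by splitting the square into induced subgraphs of
small inductiveness.
\end{abstract}


\section{Introduction}
\label{sec:intro}

Two vertices are adjacent in the square $H^2$ of a graph $H$ when a path with
at most two edges joins them in $H$. A coloring of $H^2$ assigns frequencies to
the stations of a radio network so that they do not interfere. If frequencies
are assigned to the links of a network $G$ instead, then the graph to be
colored is $L(G)^2$, the square of the line graph. Its colorings are known as
\emph{strong edge colorings} of $G$, and their color classes are the induced
matchings of $G$.

Two conjectures have guided much of the work on coloring squares; see the
survey of Cranston~\cite{Cranston}. The first is Wegner's conjecture on planar
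graphs, recently proved for large maximum degree by Lu and Wang~\cite{LuWang}.
The second was made in 1985 by Erd\H{o}s and Ne\v{s}et\v{r}il
(see~\cite{Erdos,FGST}). It asserts that every graph $G$ of maximum degree
$\Delta$ satisfies
\[
\chi(L(G)^2)\le \tfrac54\Delta^2 .
\]
For even $\Delta$, equality holds for the graph obtained from a 5-cycle by
replacing each vertex with $\Delta/2$ independent copies.

The simplest tool for such problems is \emph{inductiveness}, also called
degeneracy. If the vertices can be ordered so that each has at most $k$ earlier
neighbors, then greedy coloring uses at most $k+1$ colors. Agnarsson and
Halld\'orsson~\cite{AHouter} showed that this gives an optimal coloring of the
square of an outerplanar graph when $\Delta\ge7$. For squares of planar graphs
it gives about $\frac95\Delta$ colors and no better~\cite{AHplanar}. For line
graphs it appears to give nothing at all: if $G$ is $\Delta$-regular with girth
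at least five, then $L(G)^2$ is regular of degree $2\Delta(\Delta-1)$.

Our aim is to show that inductiveness is nevertheless very effective here,
provided that it is applied to the parts of a suitable partition, with a
separate palette for each part.

\paragraph{Our results.}
The main result, Theorem~\ref{thm:main}, is that every graph $G$ of maximum
degree $\Delta$ satisfies
\[
\chi(L(G)^2)\le \tfrac43\Delta^2+O(\Delta^{11/6}).
\]
We treat bipartite graphs separately. Faudree, Gy\'arf\'as, Schelp and
Tuza~\cite{FGST} conjectured that $\Delta^2$ colors suffice for them. Brualdi
and Quinn Massey~\cite{BQ} strengthened this to $\Delta_A\Delta_B$, where
$\Delta_A$ and $\Delta_B$ are the maximum degrees on the two sides.
Theorem~\ref{thm:main-bip} proves both conjectures up to a factor
$1+O(\Delta^{-1/6})$. For the fractional chromatic number we obtain the bounds
$\frac43\Delta^2$ and $\Delta_A\Delta_B$ for all degrees
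(Theorem~\ref{thm:frac}). Table~\ref{tab:bounds} compares the leading
coefficients with the best earlier ones known to us.

We do not reach the conjectured coefficient $\frac54$ for general graphs.
Section~\ref{sec:limit} shows why our argument stops at $\frac43$.

\begin{table}[htbp]
\begin{center}
\begin{tabular}{|l||c|c|}
\hline
 & General & Bipartite \\ \hline
Inductiveness of the whole square & $2$ & $2$ \\
Earlier upper bound on $\chi$~\cite{Davey} & $1.73$ & $1.63$ \\
Upper bound on $\chi$ proved here & $4/3$ & $1$ \\
Lower bound on $\chi$ & $5/4$ & $1$ \\ \hline
\end{tabular}
\caption{Coefficients of $\Delta^2$ in worst-case bounds for $L(G)^2$ as
$\Delta\to\infty$.}
\label{tab:bounds}
\end{center}
\end{table}

\paragraph{Related results.}
Molloy and Reed~\cite{MR97} were the first to bring the coefficient below $2$,
obtaining $1.998$. It was lowered to $1.93$ by Bruhn and Joos~\cite{BJ}, to
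$1.835$ by Bonamy, Perrett and Postle~\cite{BPP}, and to $1.772$ by Hurley,
de Joannis de Verclos and Kang~\cite{HJK}. The values in
Table~\ref{tab:bounds} come from flag algebra computations~\cite{Davey}. These
proofs show that neighborhoods in $L(G)^2$ are somewhat sparse, and then apply
a coloring theorem for graphs with sparse neighborhoods. We use neither step.

The conjecture of Brualdi and Quinn Massey is known when one side has maximum
degree two~\cite{Nak} or three~\cite{HYZ}. Hao, Yang and Yu~\cite{HYY} proved
the bound $1.676\,\Delta_A\Delta_B$ when this product is large.

For the clique number, Faron and Postle~\cite{FP} proved
$\omega(L(G)^2)\le\frac43\Delta^2$, and this was recently improved by Kumar,
Mohar and Pragada~\cite{KMP}. Our main theorem extends the bound of Faron and
Postle, asymptotically, to the chromatic number. Their proof deletes the
neighborhood of a vertex and follows the drop in the degree sums of the
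remaining edges, and we follow the same quantity.

Several other ingredients have precedents. The random process of
Section~\ref{sec:ind} is the pivot algorithm of Ailon, Charikar and
Newman~\cite{ACN}, and Lemma~\ref{lmm:cover} uses their device of examining the
first step that affects a given set. Orderings in which each vertex has little
weight among its earlier neighbors appear in the fractional local ratio method
of Bar-Yehuda et al.~\cite{BHNSS}. The use of decreasing paths to localize a
random greedy process is due to Nguyen and Onak~\cite{NO}.

\paragraph{Organization.}
Section~\ref{sec:prelim} fixes notation and introduces a weighted form of
inductiveness. Section~\ref{sec:ind} contains the main construction, and
Section~\ref{sec:bip} its bipartite counterpart. The fractional bounds are
deduced in Section~\ref{sec:frac}. Section~\ref{sec:col} turns the weightings
into ordinary colorings.


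\section{Definitions}
\label{sec:prelim}

\paragraph{Graph notation.}
All graphs are finite and simple. We write $N(v)$ for the set of neighbors of
$v$, and $N[v]=N(v)\cup\{v\}$. Two distinct edges of $G$ \emph{conflict} if
they share an end, or if an end of one is adjacent to an end of the other.
Thus conflicting edges are exactly the adjacent vertices of $L(G)^2$. If $G$
has maximum degree at most $\Delta$, then each edge conflicts with fewer than
$2\Delta^2$ others. The distance from a vertex to an edge is its distance to
the nearer end.

The \emph{fractional chromatic number} $\chi_f(L(G)^2)$ is the least total of
nonnegative coefficients on the induced matchings of $G$ such that, for every
edge, the matchings containing it have total coefficient at least one.

\paragraph{Inductiveness and load.}
The inductiveness $\ind(H)$ of a graph $H$ is the least $k$ for which $V(H)$
has an ordering in which each vertex has at most $k$ earlier neighbors. For
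$F\subseteq E(G)$ we write $\ind(F)$ for the inductiveness of the subgraph of
$L(G)^2$ induced by $F$. Conflicts are always taken in the whole of $G$. For
every partition $E(G)=E_1\cup\dots\cup E_N$, greedy coloring gives
\begin{equation}
\label{eq:parts}
\chi(L(G)^2)\le\sum_{i=1}^N\bigl(\ind(E_i)+1\bigr).
\end{equation}

\begin{definition}
\label{def:load}
A \emph{weighting} of $G$ is a function $w:E(G)\to[0,1]$. It has \emph{load at
most $k$} if the edges of positive weight have a linear ordering $\prec$ such
that each of them, say $e$, satisfies
\[
w(e)+\sum_{\substack{e'\prec e\\ e'\text{ conflicts with }e}}w(e')\ \le\ k .
\]
\end{definition}

Decreasing some of the weights preserves an upper bound on the load. We shall
look for random weightings of small load in which every edge has large expected
weight.

\paragraph{Probabilistic tools.}
We use two standard results; see~\cite{MRbook}.

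The \emph{Chernoff bounds} concern a sum $X$ of independent random variables
with values in $[0,1]$. For $0<\eps\le1$ they state that
\begin{align*}
\Pr[X\ge(1+\eps)\mu]&\le \exp(-\eps^2\mu/3) &&\text{if }\Ex X\le\mu,\\
\Pr[X\le(1-\eps)\mu]&\le \exp(-\eps^2\mu/2) &&\text{if }\Ex X\ge\mu.
\end{align*}

The \emph{Local Lemma} concerns finitely many events of probability at most
$p$, each determined by some members of a family of independent random
variables. If each event shares variables with at most $d\ge1$ others and
$4pd\le1$, then with positive probability none of the events occurs.


\section{Inductiveness}
\label{sec:ind}

Throughout this section $G$ has maximum degree at most $\Delta$, where
$\Delta\ge1$. Our goal is the following theorem.

\begin{theorem}
\label{thm:weights}
There are random weightings $w_t$ of $G$, for $0\le t\le1$, such that $w_t$
always has load at most $(2-t)\Delta$, and every edge $e$ satisfies
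\[
\frac23\int_0^1\Ex\, w_t(e)\,dt+\frac13\,\Ex\, w_1(e)\ \ge\ \frac1\Delta .
\]
\end{theorem}

The same average of the loads is
$\frac23\cdot\frac32\Delta+\frac13\Delta=\frac43\Delta$, which accounts for the
constant in our results.

\paragraph{The star process.}
Give the vertices independent labels $\lambda(v)$, uniform in $[0,1]$. We ignore
ties, which have probability zero. Start with $R=V(G)$. While $R$ is nonempty,
take the vertex $b\in R$ of smallest label, call it a \emph{center}, and delete
$N[b]$ from $R$.

Consider the set $R$ just before this deletion. Each edge $ba$ with $a\in R$ is
called a \emph{spoke}, with center $b$ and \emph{tip} $a$. Its \emph{type} is
the pair
\[
(x,y)=\left(\frac{|N(b)\cap R|}{\Delta},\ \frac{|N(a)\cap R|}{\Delta}\right)
\in(0,1]^2 .
\]
The $x\Delta$ spokes with center $b$ form the \emph{star} of $b$. A tip is
deleted at once, so each vertex is the tip of at most one spoke, and each edge
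becomes a spoke at most once.

Given the sequence of centers chosen so far, the labels of the vertices of $R$
are exchangeable. The next center is therefore uniformly distributed in $R$.

\begin{lemma}
\label{lmm:cover}
Let $g$ be a nonnegative function on $(0,1]^2$ such that
\begin{equation}
\label{eq:sym}
g(x,y)+g(y,x)\ge x+y .
\end{equation}
Give each spoke of type $(x,y)$ the value $g(x,y)$, and all other edges the
value zero. Then every edge has expected value at least $1/\Delta$.
\end{lemma}

\begin{proof}
Fix an edge $uv$. Let $Z_j$ be the value it receives at step $j$. Let $I_j$ be
the indicator of the event that both $u$ and $v$ are in $R$ before step $j$,
and at least one of them is deleted at step $j$. Every vertex is eventually
deleted, so $\sum_j I_j=1$.

Condition on the first $j-1$ centers. If $u$ or $v$ has already been deleted,
then $Z_j=I_j=0$. Otherwise let $u$ and $v$ have $x\Delta$ and $y\Delta$
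neighbors in $R$, respectively. Since $u$ and $v$ are adjacent,
$N[u]\cup N[v]=N(u)\cup N(v)$. We have $I_j=1$ exactly when the next center lies
in this set, so the conditional expectation of $I_j$ is at most
$(x+y)\Delta/|R|$.

Each of $u$ and $v$ is the next center with probability $1/|R|$. Hence the
conditional expectation of $Z_j$ is
\[
\frac{g(x,y)+g(y,x)}{|R|}\ \ge\ \frac{x+y}{|R|}.
\]
It follows that $\Ex Z_j\ge\Ex I_j/\Delta$. Now sum over $j$.
\end{proof}

The next lemma holds for every outcome of the process.

\begin{lemma}
\label{lmm:earlier}
A spoke of type $(x,y)$ conflicts with at most $(2-x-y)\Delta$ spokes from
earlier stars.
\end{lemma}

\begin{proof}
Let the spoke be $ba$, and suppose it conflicts with a spoke that has an earlier
center $b'$ and tip $a'$. Both $a$ and $b$ survived the deletion of $N[b']$.
So neither of them equals $a'$ or $b'$, and neither is adjacent to $b'$.
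Therefore $a'$ is adjacent to $a$ or to $b$.

When $b$ is chosen, at most $(1-x)\Delta$ neighbors of $b$ and at most
$(1-y)\Delta$ neighbors of $a$ have been deleted. The vertex $a'$ is one of
these, and it is the tip of only one spoke.
\end{proof}

\paragraph{The weights.}
For $t\ge0$ put
\[
f_t(x,y)=
\begin{cases}
1 & \text{if } t\le y,\\
(x+y-t)/x & \text{if } y<t<x+y,\\
0 & \text{if } t\ge x+y.
\end{cases}
\]
This function takes values in $[0,1]$. It is nondecreasing in $y$ and
nonincreasing in $t$. For $0\le t\le 1$, let $w_t(e)=f_t(x,y)$ if $e$ is a
spoke of type $(x,y)$, and let $w_t(e)=0$ if $e$ is not a spoke.

\begin{lemma}
\label{lmm:load}
The weighting $w_t$ has load at most $(2-t)\Delta$.
\end{lemma}

\begin{proof}
Order the stars as they were created. Within a star, where $x$ is constant,
order the spokes by nondecreasing $y$.

Let $e$ be a spoke of type $(x,y)$ with $w_t(e)>0$. Then $t<x+y$, and so
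$x f_t(x,y)\le x+y-t$. The spokes of its own star, up to and including $e$,
number at most $x\Delta$, and each has weight at most $f_t(x,y)$. Their total
weight is thus at most $(x+y-t)\Delta$.

By Lemma~\ref{lmm:earlier}, the conflicting spokes of earlier stars have total
weight at most $(2-x-y)\Delta$. The two bounds add up to $(2-t)\Delta$.
\end{proof}

\begin{lemma}
\label{lmm:average}
For all $x,y\in(0,1]$,
\[
g(x,y):=\frac23\int_0^1 f_t(x,y)\,dt+\frac13 f_1(x,y)\ \ge\ \frac{x+2y}{3}.
\]
\end{lemma}

\begin{proof}
We have $\int_0^\infty f_t(x,y)\,dt=y+x/2$. Put $h=\max\{0,x+y-1\}$, so that
$0\le h\le1$. Since $y\le1$,
\[
f_1(x,y)=\frac hx
\qquad\text{and}\qquad
\int_1^\infty f_t(x,y)\,dt=\frac{h^2}{2x}.
\]
Consequently
\[
g(x,y)=\frac23\left(y+\frac x2-\frac{h^2}{2x}\right)+\frac{h}{3x}
=\frac{x+2y}{3}+\frac{h(1-h)}{3x},
\]
and the last term is nonnegative.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weights}]
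The bound on the load is Lemma~\ref{lmm:load}. The function $g$ of
Lemma~\ref{lmm:average} satisfies~\eqref{eq:sym}, so Lemma~\ref{lmm:cover} gives
the bound on the expected weight.
\end{proof}

It will be convenient to use only finitely many values of $t$.

\begin{corollary}
\label{cor:discrete}
Let $q$ be a positive integer. Put $t_i=(i-1)/(2q)$ for $1\le i\le 2q$, and
$t_i=1$ for $2q<i\le3q$. Then
\[
\sum_{i=1}^{3q}(2-t_i)=4q+\frac12,
\qquad\text{and}\qquad
\sum_{i=1}^{3q}\Ex\, w_{t_i}(e)\ge\frac{3q}{\Delta}\quad\text{for every edge }e.
\]
\end{corollary}

\begin{proof}
The first sum is $4q-(2q-1)/2+q$. Since $w_t(e)$ is nonincreasing in $t$, the
second sum is at least $2q\int_0^1\Ex\, w_t(e)\,dt+q\,\Ex\, w_1(e)$. Apply
Theorem~\ref{thm:weights}.
\end{proof}


\section{Bipartite graphs}
\label{sec:bip}

In a bipartite graph we can take all centers from one side. No two tips are
then adjacent, and the weights $0$ and $1$ are enough.

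\begin{theorem}
\label{thm:bip-weights}
Let $G$ be bipartite with sides $A$ and $B$, of maximum degrees $\Delta_A$ and
$\Delta_B$. Give the vertices of $B$ independent uniform labels. For an edge
$ab$ with $a\in A$, let $w(ab)=1$ if $b$ has the smallest label in $N(a)$, and
let $w(ab)=0$ otherwise. Then $w$ has load at most $\Delta_B$, and
$\Ex\, w(e)\ge1/\Delta_A$ for every edge $e$.
\end{theorem}

\begin{proof}
We have $\Ex\, w(ab)=1/|N(a)|\ge1/\Delta_A$.

Order the edges of weight one by the labels of their ends in $B$, in any order
among edges with the same end. Let $a'b'$ precede $ab$ and conflict with it.
Each vertex of $A$ lies on at most one edge of weight one, so $a'\ne a$.

We claim that $a'\in N(b)$. This is clear if $b'=b$. Otherwise $b'$ has a
smaller label than $b$, so $b'\notin N(a)$. As $G$ is bipartite, the conflict
must then come from an edge $a'b$, which proves the claim.

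Thus $ab$ and its earlier conflicting edges have distinct ends in $N(b)$. Their
number is at most $\Delta_B$.
\end{proof}


\section{The fractional chromatic number}
\label{sec:frac}

The weightings give fractional colorings directly, for all degrees.

\begin{theorem}
\label{thm:frac}
Every graph $G$ of maximum degree $\Delta$ satisfies
$\chi_f(L(G)^2)\le\frac43\Delta^2$. If $G$ is bipartite, then
$\chi_f(L(G)^2)\le\Delta_A\Delta_B$.
\end{theorem}

\begin{proof}
Let $w$ be a weighting of load at most $k$. Go through the edges of positive
weight in the order of Definition~\ref{def:load}. Assign to each edge $e$ a
finite union of subintervals of $[0,k)$, of total length $w(e)$, that avoids the
sets of the earlier conflicting edges. The bound on the load leaves room for
this.

The edges whose sets contain a given point form an induced matching. Hence $w$
is a nonnegative combination of indicator functions of induced matchings, with
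total coefficient at most $k$. The same holds for $\Ex\, w$ if $w$ is random and
always has load at most $k$.

Add these combinations for the weightings in Corollary~\ref{cor:discrete}, and
multiply by $\Delta/(3q)$. This gives
\[
\chi_f(L(G)^2)\le\frac{4q+\frac12}{3q}\,\Delta^2 ,
\]
and we let $q\to\infty$. In the bipartite case, take the combination for the
weighting of T~\ref{thm:bip-weights} and multiply it by $\Delta_A$.
\end{proof}

Since $\omega\le\chi_f$, this reproves the clique bound of Faron and
Postle~\cite{FP}. Averaging over the matchings in a fractional coloring also
gives the following.

\begin{corollary}
For any nonnegative values on the edges of a graph of maximum degree
$\Delta\ge1$, some induced matching carries at least a fraction
$3/(4\Delta^2)$ of the total value.
\end{corollary}


\section{The chromatic number}
\label{sec:col}

In this section $\Delta$ is larger than a suitable absolute constant, and
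\[
\eps=\Delta^{-1/6},\qquad K=\lceil\Delta^{7/12}\rceil .
\]
We shall sample enough weightings to give each edge total weight about $K$ or
more. Each edge then joins one of these weightings at random. The edges that
join a weighting of load $k$ will have inductiveness at most about $k/K$.

\subsection{From weightings to partitions}

Call a random weighting of $G$ \emph{$r$-local} if it is a function of
independent random variables attached to the vertices of $G$, and the weight of
each edge depends only on the variables within distance $r$ of that edge.

\begin{lemma}
\label{lmm:round}
Let $G$ have maximum degree at most $\Delta$. Let $W_1,\dots,W_N$ be independent
$r$-local random weightings of $G$, where $N\le\Delta^2$ and
$r\le\Delta^{1/5}$. Suppose that $W_i$ always has load at most $k_i$, where
$k_i\ge\Delta$, and that $\sum_i\Ex\, W_i(e)\ge K$ for every edge $e$. Then
$E(G)$ has a partition into sets $E_1,\dots,E_N$ with
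\[
\ind(E_i)+1\le(1+4\eps)\,\frac{k_i}{K}\qquad\text{for all }i.
\]
\end{lemma}

\begin{proof}
We first choose the weightings. For a fixed edge $e$, the variables
$W_1(e),\dots,W_N(e)$ are independent and lie in $[0,1]$. So the inequality
\begin{equation}
\label{eq:covered}
\sum_i W_i(e)\ge(1-\eps)K
\end{equation}
fails with probability at most $\exp(-\eps^2K/2)\le\exp(-\Delta^{1/4}/2)$.

This event shares variables only with the events of edges that have an end
within distance $2r$ of $e$. There are at most
$4\Delta^{2r+1}=\exp(O(\Delta^{1/5}\log\Delta))$ such edges. By the Local Lemma,
some outcome satisfies~\eqref{eq:covered} for all edges. Fix it, and fix for
each $i$ an ordering $\prec_i$ that witnesses the load of $W_i$.

Next we choose the partition. Independently for each edge $e$, place $e$ in one
part, selecting $E_i$ with probability
\[
\frac{W_i(e)}{\sum_jW_j(e)}\ \le\ \frac{W_i(e)}{(1-\eps)K}.
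\]
Whenever $W_i(e)>0$, let $X_{e,i}$ count the edges $e'\in E_i$ that conflict
with $e$ and satisfy $e'\prec_i e$. This is a sum of independent indicators,
with expectation at most $\mu_i=k_i/((1-\eps)K)$. Since $\mu_i\ge\Delta/K$,
\[
\Pr[X_{e,i}\ge(1+\eps)\mu_i]\ \le\ \exp\left(-\frac{\eps^2\Delta}{3K}\right)
\ \le\ \exp(-\Delta^{1/12}/6).
\]
Each such event depends on the choices of fewer than $2\Delta^2$ edges, and each
choice affects fewer than $2\Delta^2N$ events. So each event shares variables
with at most $4\Delta^6$ others. By the Local Lemma we can avoid them all.

The ordering $\prec_i$ now shows that
$\ind(E_i)\le(1+\eps)\mu_i\le(1+3\eps)k_i/K$. Since $\eps k_i/K\ge1$, the lemma
follows.
\end{proof}

\subsection{The bipartite case}

\begin{theorem}
\label{thm:main-bip}
Let $G$ be a bipartite graph whose sides have maximum degrees $\Delta_A$ and
$\Delta_B$. If $\Delta=\max\{\Delta_A,\Delta_B\}$ is sufficiently large, then
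\[
\chi(L(G)^2)\le\bigl(1+4\Delta^{-1/6}\bigr)\Delta_A\Delta_B .
\]
\end{theorem}

\begin{proof}
Name the sides so that $\Delta_B=\Delta$. The weighting of
Theorem~\ref{thm:bip-weights} is $1$-local. Apply Lemma~\ref{lmm:round} to
$N=K\Delta_A$ independent copies of it, with $k_i=\Delta_B$, and
use~\eqref{eq:parts}.
\end{proof}

Complete bipartite graphs need $\Delta_A\Delta_B$ colors, so the leading term is
optimal for every ratio of the two degrees.

\subsection{The general case}

The star process is not local, since the fate of a vertex may depend on distant
labels. We repair this by adding pendant vertices and discarding a few unlikely
outcomes at each edge. Put
\[
m=\lceil\eps\Delta\rceil,\qquad D=\Delta+m .
\]
Let $G^+$ be obtained from $G$ by attaching $m$ new pendant vertices to every
vertex. It has maximum degree at most $D$, and two edges of $G$ conflict in
$G^+$ exactly when they conflict in $G$. In this subsection $w_t$ denotes the
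weighting of Section~\ref{sec:ind} for the graph $G^+$, with $D$ in place of
$\Delta$.

\begin{lemma}
\label{lmm:local}
There is an integer $r\le\Delta^{1/5}$ with the following property. For each
$t\in[0,1]$ there is an $r$-local random weighting $w'_t$ of $G$ that always has
load at most $(2-t)D$ and satisfies
\[
\Ex\, w'_t(e)\ge\Ex\, w_t(e)-\Delta^{-3}\qquad\text{for every }e\in E(G).
\]
\end{lemma}

\begin{proof}
Put $\tau=(4\ln\Delta)/m$ and $\ell=\lceil6D\tau\rceil$. Then $\tau<1$,
$\ell\ge24\ln\Delta$, and $\ell=O(\Delta^{1/6}\log\Delta)$. We take $r=\ell+1$.

A \emph{chain} is a path $z_1\cdots z_\ell$ in $G^+$ with
\[
\tau\ge\lambda(z_1)>\lambda(z_2)>\dots>\lambda(z_\ell).
\]
Call an edge $e$ of $G$ \emph{good} if
\begin{enumerate}
\item[(i)] each end of $e$ has a new pendant neighbor with label at most $\tau$,
and
\item[(ii)] no chain starts within distance $2$ of $e$.
\end{enumerate}
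Let $w'_t(e)=w_t(e)$ if $e$ is good, and $w'_t(e)=0$ otherwise. The bound on the
load follows from Lemma~\ref{lmm:load}.

Condition (i) fails with probability at most $2(1-\tau)^m\le2\Delta^{-4}$. There
are at most $4D^2$ vertices within distance $2$ of $e$. Each starts at most
$D^{\ell-1}$ paths on $\ell$ vertices, and each such path is a chain with
probability $\tau^\ell/\ell!$. Using $\ell!\ge(\ell/3)^\ell$, we see that (ii)
fails with probability at most
\[
4D\,\frac{(D\tau)^\ell}{\ell!}\ \le\ 4D\,2^{-\ell}\ \le\ \Delta^{-4}.
\]
So $e$ is good with probability at least $1-\Delta^{-3}$. As $w_t(e)\le1$, this
gives the bound on the expectation.

It remains to check locality. Whether $e$ is good is determined by the labels
within distance $\ell+1$ of $e$. Suppose that it is good. An end of $e$ can be a
center only if its label is smaller than those of all its pendant neighbors,
since otherwise it is deleted before its turn. By (i), its label is then at most
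$\tau$.

Whether $e$ is a spoke, and of which type, depends only on which vertices within
distance $1$ of $e$ have been deleted when an end of $e$ is chosen. Hence
$w_t(e)$ is determined by the centers that lie within distance $2$ of $e$ and
have label at most $\tau$, together with their labels.

Let $z$ be any vertex within distance $2$ of $e$ with $\lambda(z)\le\tau$. A
vertex is a center if and only if none of its neighbors of smaller label is a
center. Applied recursively from $z$, this rule follows paths with decreasing
labels. By (ii) these paths have at most $\ell-1$ vertices. The recursion
therefore reads only labels within distance $\ell-1$ of $z$.

Thus $w'_t(e)$ is a function of the labels within distance $\ell+1$ of $e$ in
$G^+$. If we regard the labels of the new pendant vertices as attached to their
neighbors in $G$, then $w'_t$ is $r$-local.
\end{proof}

We can now prove the main theorem.

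\begin{theorem}
\label{thm:main}
Every graph $G$ of sufficiently large maximum degree $\Delta$ satisfies
\[
\chi(L(G)^2)\le\tfrac43\Delta^2+10\Delta^{11/6}.
\]
\end{theorem}

\begin{proof}
Let $q=\lceil(1+\eps)KD/3\rceil$ and $N=3q$, so that $N\le\Delta^2$. Take
$t_1,\dots,t_N$ as in Corollary~\ref{cor:discrete}. Let $W_1,\dots,W_N$ be
independent, with $W_i$ distributed as the weighting $w'_{t_i}$ of
Lemma~\ref{lmm:local}. Then $W_i$ has load at most $k_i=(2-t_i)D$, and
$k_i\ge\Delta$.

By Corollary~\ref{cor:discrete}, applied to $G^+$, every edge $e$ of $G$
satisfies
\[
\sum_i\Ex\, W_i(e)\ \ge\ N\left(\frac1D-\frac1{\Delta^{3}}\right)
\ \ge\ (1+\eps)K\left(1-\frac{D}{\Delta^3}\right)\ \ge\ K .
\]
So Lemma~\ref{lmm:round} applies. Since $\sum_ik_i=(4q+\frac12)D$,
inequality~\eqref{eq:parts} gives
\[
\chi(L(G)^2)\ \le\ (1+4\eps)\,\frac{(4q+\frac12)D}{K}
\ \le\ (1+4\eps)\left(\frac43(1+\eps)D^2+\frac{5D}{K}\right).
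\]
Finally, $D\le(1+\eps)\Delta+1$. The right side is therefore at most
$\frac43\bigl(1+7\eps+O(\eps^2)\bigr)\Delta^2$, which is less than
$\frac43\Delta^2+10\eps\Delta^2$ for large $\Delta$.
\end{proof}

\subsection{The limit of the method}
\label{sec:limit}

One might hope to reach $\frac54$ with better functions than $f_t$. The
following example shows that this is impossible if weights depend only on types,
coverage is ensured by~\eqref{eq:sym}, and the loads are bounded over all
outcomes.

\begin{observation}
\label{obs:limit}
Let $\Delta=2^s$ with $s\ge1$. There is a graph of maximum degree $\Delta$, and
an outcome of the star process on it, with the following property. For each
$j=0,\dots,s-1$ there is a star of $2^{-j}\Delta$ spokes of type
$(2^{-j},2^{-j})$, and the spokes of these $s$ stars pairwise conflict.
\end{observation}

\begin{proof}
For $0\le j<s$, take a vertex $b_j$ and a set $S_j$ of $2^{s-j}$ vertices, split
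into halves $S'_j$ and $S''_j$. Join $b_j$ to all of $S_j$. For $i<j$, join
$b_j$ to all of $S'_i$, and join all of $S_j$ to all of $S''_i$.

Each vertex of $\{b_j\}\cup S_j$ has exactly $\Delta-2^{s-j}$ neighbors in the
earlier sets. So $b_j$ has degree $\Delta$. A vertex of $S'_j$ has $s-j$ other
neighbors, and a vertex of $S''_j$ has $2^{s-j}-1$. We may therefore add pendant
vertices until every vertex of every $S_j$ has degree $\Delta$.

Give $b_0,\dots,b_{s-1}$ the smallest labels, in this order. Then $b_j$ is a
center whose tips form $S_j$, and its spokes have the stated type. Each tip of
an earlier star is adjacent to $b_j$ or to all of $S_j$, so all these spokes
conflict.
\end{proof}

Condition~\eqref{eq:sym} forces $g(x,x)\ge x$. The clique of
Observation~\ref{obs:limit} then has total weight at least
$\sum_{j<s}4^{-j}\Delta=\frac43(1-\Delta^{-2})\Delta$, and the load of a
weighting is at least the weight of any clique.

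A proof of the coefficient $\frac54$ along these lines would thus have to use
more than the type of a spoke, or balance different outcomes against each other.
It would also determine the largest clique number of $L(G)^2$ asymptotically,
which to our knowledge remains open.


\end{document}
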